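\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\covgon}{cov.gon}
\DeclareMathOperator{\St}{St}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\KK}{\mathcal K}
\newcommand{\mm}{\mathfrak m}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
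\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{question}{Question}

\title[Large groups of birational transformations]{Non-simplicity of large groups of birational transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\PGL_2(\CC)$ is the only uncountable simple group that is the group of birational transformations of a complex variety. This answers a question of Cantat in every dimension. The main step is to show that $\Bir(X)$ is residually countable exactly when $X$ is not ruled. We also determine all uncountable simple subnormal subgroups of $\Bir(X)$: they are the groups $\PSL_2(\CC(B))$ attached to invariant rulings $X\dashrightarrow B$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Normal subgroups in birational geometry}
Let $X$ be a complex algebraic variety and let $\Bir(X)$ be its group of birational transformations. For $X=\PP^1$ this is the simple group $\PGL_2(\CC)$. The Cremona groups $\Bir(\PP^n)$ with $n\ge2$ are not simple. This was shown for $n=2$ by S.~Cantat and S.~Lamy \cite{CL}, using small cancellation. For $n\ge3$ it is due to J.~Blanc, S.~Lamy and S.~Zimmermann, whose proof is based on the Sarkisov program and on the boundedness of Fano varieties. Their method applies to a large class of conic bundles, and gives in particular the following statement.

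\begin{thm}[{\cite[Theorem B]{BLZ}}]\label{thm:BLZ}
If $B$ is a complex variety of dimension at least $2$, then there is a surjective homomorphism $\Bir(B\times\PP^1)\to\bigoplus_\ZZ\ZZ/2$.
\end{thm}

J.~Blanc and E.~Yasinsky \cite{BY} then treated del Pezzo fibrations of degree $3$ over a curve. Further quotients have since been obtained from Severi--Brauer surfaces \cite{BSY} and from motivic invariants \cite{LS}. Each of these constructions requires specific birational maps on a specific kind of variety.

\subsection{Can $\Bir(X)$ be large and simple?}
The paper \cite{BY} was motivated by the following problem, recorded in \cite[\S1.2]{BY}.

\begin{question}[S.~Cantat]
Can the group $\Bir(X)$ of a complex variety be infinite-dimensional and, at the same time, simple as an abstract group?
\end{question}

The answer is negative for curves and surfaces \cite[\S1.2]{BY}. Already for threefolds, the results above leave aside del Pezzo fibrations of low degree and general $\QQ$-Fano varieties. In higher dimension a case-by-case study of Mori fiber spaces is out of reach. Our main result settles the question in all dimensions.

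\begin{maintheorem}\label{thm:A}
Let $X$ be a complex variety such that $\Bir(X)$ is uncountable. Then $\Bir(X)$ is simple if and only if $X$ is a rational curve.
\end{maintheorem}

The group $\Bir(X)$ is uncountable as soon as it contains a non-constant algebraic family. So Cantat's question has a negative answer. As a special case, we settle the degree $2$ case of the problem raised in \cite[Remark 1.3]{BY}.

\begin{cor}\label{cor:dP2}
If $X\to B$ is a del Pezzo fibration of degree $2$ over a complex curve, then $\Bir(X)$ is not simple.
\end{cor}

\subsection{Ruled and non-ruled varieties}
Recall that $X$ is \emph{ruled} if it is birational to a product $B\times\PP^1$. This is much more restrictive than being uniruled: a smooth cubic threefold is not ruled, although its group of birational transformations is infinite-dimensional. A group is \emph{residually countable} if each of its non-trivial elements has non-trivial image in some countable quotient. Theorem~\ref{thm:A} is deduced from the following dichotomy.

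\begin{maintheorem}\label{thm:B}
For a complex variety $X$, the following are equivalent:
\begin{enumerate}
\item $X$ is not ruled;
\item $\Bir(X)$ is residually countable;
\item $\Bir(X)$ has a torsion-free normal subgroup of countable index;
\item every simple subgroup of $\Bir(X)$ is countable.
\end{enumerate}
Moreover, a non-trivial group $\Bir(X)$ has a non-trivial countable quotient if and only if $X$ is birational neither to $\PP^1$ nor to $\PP^2$.
\end{maintheorem}

That the abstract group $\Bir(X)$ detects ruledness was proved, by a different method, by A.~Regeta, C.~Urech and I.~van Santen \cite{RUS}; see also \cite{CERUS}. Simple subgroups of $\Bir(X)$ for surfaces were studied in \cite{Ure}.

One might suspect that Theorem~\ref{thm:A} only reflects the presence of a small quotient. The commutator subgroup could still be simple, and so could the subgroup generated by all connected algebraic subgroups, which is considered in \cite{BY}. We show that this happens only in the obvious situation. Recall that a subgroup $N\subseteq G$ is \emph{subnormal} if there is a chain $N=N_0\lhd N_1\lhd\dots\lhd N_s=G$.

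\begin{maintheorem}\label{thm:C}
Let $X$ be a complex variety and let $N$ be an uncountable subnormal subgroup of $\Bir(X)$. Then $N$ is simple if and only if $X$ is birational to a product $B\times\PP^1$ in such a way that $\Bir(X)$ preserves the subfield $\CC(B)\subset\CC(X)$ and $N=\PSL_2(\CC(B))$.
\end{maintheorem}

\subsection{The idea of the proof and a more precise statement}
For non-ruled varieties we do not use the Minimal Model Program. The normal subgroups come instead from valuations of the field $\CC$.

Let $k\subset\CC$ be a countable algebraically closed subfield over which a smooth projective model $X_k$ of $X$ is defined. Let $\VV_k$ be the set of valuation rings $R$ of $\CC$ that contain $k$ and whose residue field is $k$. We regard a birational transformation of $X$ as a family of birational transformations of $X_k$, parametrized by its coefficients. We show that this family has a limit along every $R\in\VV_k$.

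\begin{maintheorem}\label{thm:D}
Assume that $X$ is not ruled. For every $R\in\VV_k$ there is a homomorphism
\[
\rho_R\colon\Bir(X)\longrightarrow\Bir(X_k)
\]
which is the identity on the countable subgroup $\Bir(X_k)$. Thus $\Bir(X)=N_R\rtimes\Bir(X_k)$, where $N_R$ is the kernel of $\rho_R$. Moreover:
\begin{enumerate}
\item the intersection of all the $N_R$ is trivial;
\item each $N_R$ has a total order invariant under left and right multiplication, and meets every simple subgroup of $\Bir(X)$ trivially;
\item if $\Bir(X)$ is uncountable, then there are $2^{2^{\aleph_0}}$ distinct subgroups among the $N_R$, and $\Bir(X)$ is isomorphic to a proper quotient of itself.
\end{enumerate}
\end{maintheorem}

The geometric input is the specialization theorem of T.~Matsusaka and D.~Mumford \cite{MM}. Over a discrete valuation ring, the resulting homomorphism was studied by N.~Chen, L.~Ji and D.~Stapleton \cite{CJS}. They showed that its kernel has no torsion prime to the residue characteristic, and applied this to degenerations of hypersurfaces. Here the variety does not degenerate: we work with the constant family, over valuation rings of infinite rank whose fraction field is all of $\CC$. The groups $N_R$ are analogous to the classical congruence subgroups of anisotropic orthogonal groups over non-archimedean fields \cite[Chapter V]{Art}.

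Theorems~\ref{thm:D}, \ref{thm:B} and \ref{thm:A} are proved in Section~\ref{sec:spec}. For Theorem~\ref{thm:C} it then remains to treat ruled varieties whose ruling is not invariant. In Section~\ref{sec:subnormal} we use the results of \cite{BLZ} to make $\Bir(X)$ act on a tree, in the spirit of the amalgam decompositions of \cite{LZ,BLZ}. Cross-ratios of rulings then provide a segment with finite stabilizer.

\begin{rem}
Some largeness assumption is needed in Theorem~\ref{thm:A}, since the Klein quartic has a simple automorphism group of order $168$. We do not know whether $\Bir(X)$ can be simple and countably infinite. Such a group would be zero-dimensional.
\end{rem}

\section{Preliminaries}

\subsection{Notation and conventions}
Varieties are irreducible and reduced, finite sets are countable, and simple groups are non-trivial. We use the following notation throughout.
\begin{itemize}
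\item $X$ is a smooth projective complex variety of dimension $n$, with function field $L$. We identify $G=\Bir(X)$ with $\Aut(L/\CC)$ by $\varphi\mapsto(\varphi^{-1})^*$.
\item $k\subset\CC$ is an algebraically closed subfield, and $X_k$ is a $k$-variety whose base change to $\CC$ is $X$. Its function field is $E$. We do not assume $k$ countable unless we say so.
\item For $k\subseteq F\subseteq\CC$, we write $F(X)\subseteq L$ for the fraction field of $F\otimes_kE$, and we view $G_F=\Aut(F(X)/F)$ as a subgroup of $G$.
\end{itemize}
Every element of $G$ lies in $G_F$ for some $F$ finitely generated over $k$. If $k$ is countable, then so is $G_k=\Bir(X_k)$. If $X$ is not ruled, then $X_k$ is not ruled over $k$.

\subsection{Gauss valuations}\label{sec:gauss}
Elements of $\VV_k$ are supplied by Chevalley's extension theorem.

\begin{lem}[{\cite[Theorem 5.21]{AM}}]\label{lem:chevalley}
Let $A\subset\CC$ be a $k$-subalgebra. Every $k$-algebra homomorphism $A\to k$ is the restriction of the residue map of some $R\in\VV_k$ containing $A$.
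\end{lem}

Let $R\in\VV_k$, with maximal ideal $\mm$ and valuation $v$. The quotient of $R\otimes_kE$ by $\mm\otimes_kE$ is $E$. Hence
\[
\OO_R=(R\otimes_kE)_{\mm\otimes_kE}\subset L
\]
is a local ring with residue field $E$. We write $f\mapsto\overline f$ for its residue map.

A non-zero element of $\CC\otimes_kE$ can be written as $\sum c_i\otimes e_i$ with the $e_i$ linearly independent over $k$. Dividing by a coefficient $c_i$ of minimal valuation gives a unit of $\OO_R$. Therefore every element of $L^*$ has the form $cu$, with $c\in\CC^*$ and $u\in\OO_R^*$. It follows that $\OO_R$ is a valuation ring of $L$, with valuation $w(cu)=v(c)$. This is the \emph{Gauss valuation} attached to $R$.

\subsection{The Sarkisov program}\label{sec:sarkisov}
This paragraph and the next are needed only for Theorem~\ref{thm:C}. We use the notion of a \emph{rank $r$ fibration} $T/S$ from \cite[\S3]{BLZ}; see also \cite[\S2]{BY}. The base $S$ is projective and is klt for a suitable boundary.

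Rank $1$ fibrations are the $\QQ$-factorial terminal Mori fiber spaces. A rank $2$ fibration $T/S$ dominates exactly two of them, $Y_1/S_1$ and $Y_2/S_2$, through birational contractions $T\dashrightarrow Y_i$ and surjective morphisms $S_i\to S$ with connected fibers. The induced map $Y_1\dashrightarrow Y_2$ is a \emph{Sarkisov link} over $S$. It is \emph{of type} II if both maps $T\dashrightarrow Y_i$ contract a divisor. The links dominated by a given rank $3$ fibration form a cycle, called an \emph{elementary relation}.

A \emph{model} of $X$ is a rank $1$ fibration $Y/S$ together with a birational map $Y\dashrightarrow X$, up to isomorphism. Let $\mathcal S$ be the $2$-complex whose vertices are the models, whose edges are the Sarkisov links compatible with the maps to $X$, and whose faces are the elementary relations. The group $G$ acts on $\mathcal S$. Birational maps between Mori fiber spaces are generated by links and isomorphisms, and relations between links are generated by elementary relations. In terms of $\mathcal S$, this reads as follows.

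\begin{thm}[{\cite{HM13}, \cite[Theorem 4.28]{BLZ}}]\label{thm:sarkisov}
If $X$ is birational to a Mori fiber space, then $\mathcal S$ is connected and simply connected.
\end{thm}

We call a link over $S$ \emph{vertical} if $\dim S=n-1$. The morphisms $S_i\to S$ are then birational. For a vertical link $\chi$ of type II, the two contracted divisors map onto the same prime divisor $\Gamma\subset S$ \cite[\S3]{BLZ}. One sets $\covgon(\chi)=\covgon(\Gamma)$, the least gonality of the curves in a family covering $\Gamma$. This is a birational invariant of $\Gamma$, equal to $1$ exactly when $\Gamma$ is uniruled.

\begin{prop}[{\cite[Proposition 5.3]{BLZ}}]\label{prop:bound}
Assume $n\ge3$. There is an integer $d\ge1$, depending only on the birational class of $X$, with the following property. If an elementary relation of $\mathcal S$ contains a vertical link $\chi$ of type {\rm II} with $\covgon(\chi)>d$, then it comes from a rank $3$ fibration whose base has dimension $n-1$.
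\end{prop}

\subsection{Acylindrically hyperbolic groups}
We refer to \cite{Osi} for the definition of this class of groups. Only the following properties will be used.

\begin{thm}\label{thm:AH}
\leavevmode
\begin{enumerate}
\item Let a group that is not virtually cyclic act on a simplicial tree. If the axis of some hyperbolic element contains a segment with finite pointwise stabilizer, then the group is acylindrically hyperbolic {\rm\cite[Corollary 4.3]{MO}}.
\item An infinite normal subgroup of an acylindrically hyperbolic group is acylindrically hyperbolic {\rm\cite[Corollary 1.5]{Osi}}.
\item An acylindrically hyperbolic group has a non-trivial free normal subgroup, and so is not simple {\rm\cite[Theorem 8.7]{DGO}}.
\item The group $\Bir(\PP^2)$ is acylindrically hyperbolic {\rm\cite{CL,DGO,Lon}}.
\end{enumerate}
\end{thm}

\section{Specialization on non-ruled varieties}\label{sec:spec}

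Until \S\ref{sec:proofAB}, we assume that $X$ is not ruled. If $s$ is a closed point of a $k$-variety $S$, we denote by $\xi_s$ the generic point of the fiber $\{s\}\times X_k\subset S\times X_k$.

\subsection{Families of birational maps do not degenerate}
We start with the case of the Matsusaka--Mumford theorem \cite{MM} that we need, and recall its proof.

\begin{lem}\label{lem:curve}
Let $C$ be a smooth curve over $k$, and let $\Psi$ be a birational transformation of $C\times X_k$ over $C$. For every closed point $c\in C$, the map $\Psi$ is a local isomorphism at $\xi_c$, and $\Psi(\xi_c)=\xi_c$.
\end{lem}

\begin{proof}
Let $Y$ be the normalization of the closure of the graph of $\Psi$ in $C\times X_k\times X_k$. The two projections $p,q\colon Y\to C\times X_k$ are projective and birational. Let $D\subset Y$ be the strict transform of $\{c\}\times X_k$ under $p$. It is birational to $X_k$, so it is not ruled.

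By Abhyankar's lemma \cite[Theorem VI.1.2]{Kol}, every exceptional divisor of a proper birational morphism from a normal variety to a smooth variety is ruled. Hence $q(D)$ is a divisor. It lies over $c$, so it equals $\{c\}\times X_k$. Thus $p$ and $q$ are both local isomorphisms at the generic point of $D$, and both send it to $\xi_c$.
\end{proof}

The same conclusion holds over a base of any dimension, after a birational modification of the base.

\begin{lem}\label{lem:base}
Let $F\subset\CC$ be finitely generated over $k$, and let $g\in G_F$. There is a smooth projective $k$-variety $S$ with function field $F$ such that, for every closed point $s\in S$, the automorphism $g$ of $F(X)=k(S\times X_k)$ restricts to an automorphism of the local ring $\OO_{S\times X_k,\xi_s}$.
\end{lem}

\begin{proof}
We may assume $F\ne k$. The closure of the graph of $g$ is an $F$-point of the Hilbert scheme of $X_k\times X_k$. By resolution of singularities and of indeterminacies, this point extends to a morphism from a smooth projective variety $S$ with function field $F$. We obtain a closed subscheme
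\[
Z\subset S\times X_k\times X_k
\]
which is flat over $S$ and has integral generic fiber. So $Z$ is integral, and all its fibers $Z_s$ have dimension $n$. The two projections $p,q\colon Z\to S\times X_k$ are projective and birational, and $g$ is the birational map $qp^{-1}$.

Fix a closed point $s\in S$. Since $\dim Z_s=n$, the fibers $p^{-1}(\xi_s)$ and $q^{-1}(\xi_s)$ are finite. By Zariski's main theorem, $p$ and $q$ are isomorphisms over a neighborhood of $\xi_s$. It remains to see that the two points $p^{-1}(\xi_s)$ and $q^{-1}(\xi_s)$ coincide.

Let $W\subset Z$ be a dense open subset on which $p$ and $q$ are open immersions. Its image in $S$ is open, by flatness. Choose a smooth irreducible curve $C$, a point $c\in C$, and a morphism $C\to S$ that sends $c$ to $s$ and meets the image of $W$. The two projections embed $W\times_SC$ as a non-empty open subset of $C\times X_k$. They therefore define a birational transformation $\Psi$ of $C\times X_k$ over $C$. The closure of the graph of $\Psi$ is contained in $Z\times_SC$. By Lemma~\ref{lem:curve}, it contains a point whose two projections are both $\xi_c$. The image of this point in $Z$ is sent to $\xi_s$ by both $p$ and $q$.
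\end{proof}

\subsection{The retractions}

\begin{prop}\label{prop:retraction}
For every $R\in\VV_k$, the group $G$ preserves the ring $\OO_R$ and the Gauss valuation $w$. Its action on the residue field is a homomorphism $\rho_R\colon G\to G_k$ which is the identity on $G_k$. If $g\in G_F$ with $F$ finitely generated over $k$, then $\rho_R(g)$ depends only on $g$ and $R\cap F$.
\end{prop}

\begin{proof}
Let $g\in G_F$ and take $S$ as in Lemma~\ref{lem:base}. Since $S$ is projective, the valuation ring $R\cap F$ dominates the local ring of a unique point $s\in S$. The residue field of $s$ embeds in $k$, so $s$ is closed. The ring
\[
\OO_{S\times X_k,\xi_s}=(\OO_{S,s}\otimes_kE)_{\mm_s\otimes_kE}
\]
is dominated by $\OO_R$ and has the same residue field $E$. By Lemma~\ref{lem:base}, $g$ acts on this ring, and so induces an automorphism $\overline g\in G_k$ of $E$. In particular, for $e\in E$ we have $g(e)\in\OO_R$ and $\overline{g(e)}=\overline g(e)$.

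As $g$ is $\CC$-linear, every $f\in R\otimes_kE$ satisfies
\[
g(f)\in\OO_R\qquad\text{and}\qquad\overline{g(f)}=\overline g\bigl(\,\overline f\,\bigr).
\]
If $f\notin\mm\otimes_kE$, then $g(f)$ is therefore a unit. Hence $g(\OO_R)\subseteq\OO_R$, and the same argument for $g^{-1}$ gives equality. The induced automorphism of the residue field is $\overline g$, which depends only on $g$ and $s$. It equals $g$ when $g\in G_k$. Finally, $w(g(cu))=w(c\,g(u))=v(c)$ for $c\in\CC^*$ and $u\in\OO_R^*$, so $g$ preserves $w$.
\end{proof}

\begin{rem}
The proposition fails on $B\times\PP^1$. If $t$ is the coordinate on $\PP^1$ and $c\in\mm\setminus\{0\}$, the map $t\mapsto ct$ does not preserve $w$.
\end{rem}

\subsection{The congruence filtration}
Fix $R\in\VV_k$, and let $N_R$ be the kernel of $\rho_R$.

\begin{prop}\label{prop:kernel}
The group $N_R$ has a bi-invariant total order, and has no simple subgroup.
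\end{prop}

\begin{proof}
Write $E=k(x_1,\dots,x_m)$. For $g\in G$, put $\nu(g)=\min_iw(g(x_i)-x_i)$, which is infinite only for $g=1$. The ring $\OO_R$ is a localization of $R[x_1,\dots,x_m]$. So $g$ is congruent to the identity modulo an ideal of $\OO_R$ as soon as this holds on the $x_i$. Therefore
\[
\nu(g)=\min_{f\in\OO_R}w(g(f)-f).
\]
We have $N_R=\{\nu>0\}$. Since $G$ preserves $w$, the set $N^\gamma=\{\nu\ge\gamma\}$ is a normal subgroup of $G$ for each $\gamma>0$ in the value group.

For each such $\gamma$, fix $c_\gamma\in\CC$ with $v(c_\gamma)=\gamma$. For $g\in N^\gamma$ and $f\in\OO_R$, consider the residue of $(g(f)-f)/c_\gamma$. It depends only on $\overline f$, because the maximal ideal of $\OO_R$ is $\mm\OO_R$. We obtain an element $D_\gamma(g)\in\End_k(E)$, which is zero if and only if $\nu(g)>\gamma$. Now use the identities
\[
gh(f)-f=g\bigl(h(f)-f\bigr)+\bigl(g(f)-f\bigr),\qquad hgh^{-1}(f)-f=h\bigl(g(f')-f'\bigr),
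\]
where $f'=h^{-1}(f)$. Since $N_R$ acts trivially on the residue field, they show that $D_\gamma\colon N^\gamma\to(\End_k(E),+)$ is a homomorphism, and that it is invariant under conjugation by $N_R$.

Choose a translation-invariant total order on the $\QQ$-vector space $\End_k(E)$. Let $P$ be the set of $g\in N_R\setminus\{1\}$ with $D_{\nu(g)}(g)>0$. Then $N_R=P\sqcup\{1\}\sqcup P^{-1}$, and $P$ is invariant under conjugation in $N_R$. If $g,h\in P$ and $\gamma=\min\{\nu(g),\nu(h)\}$, then $D_\gamma(gh)=D_\gamma(g)+D_\gamma(h)>0$, so $gh\in P$. Thus $P$ is the positive cone of a bi-invariant total order.

Suppose that $H\subseteq N_R$ is simple. Take $g\in H\setminus\{1\}$ and $\gamma=\nu(g)$. The normal subgroup $H\cap N^\gamma$ of $H$ is non-trivial, so it equals $H$. As $D_\gamma(g)\ne0$, the map $D_\gamma$ embeds $H$ in a torsion-free abelian group. This is impossible for a simple group.
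\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}
Here $k$ is countable. The retractions are given by Proposition~\ref{prop:retraction}. If $H\subseteq G$ is simple, then $H\cap N_R$ is either trivial or equal to $H$. So (2) follows from Proposition~\ref{prop:kernel}.

We prove (1). Let $g\in G\setminus\{1\}$, and choose $e\in E$ with $g(e)\ne e$. Write $g(e)-e=a/b$, with $a,b\in\CC\otimes_kE$ non-zero. Expand $a$ and $b$ in a $k$-basis of $E$. Let $A\subset\CC$ be the $k$-algebra generated by the finitely many non-zero coefficients and their inverses. The Nullstellensatz gives a $k$-algebra homomorphism $A\to k$, so by Lemma~\ref{lem:chevalley} some $R\in\VV_k$ contains $A$. The non-zero coefficients are units of $R$, hence $a$ and $b$ are units of $\OO_R$. Then $\rho_R(g)(e)-e=\overline a/\overline b\ne0$, and $g\notin N_R$.

We prove (3). As $G$ is uncountable, there is an element $g\in G\setminus G_k$. Take any $R_0\in\VV_k$. After replacing $g$ by $g\rho_{R_0}(g)^{-1}$, we may assume $g\in N_{R_0}$. By (1), there is $R_1\in\VV_k$ with $g\notin N_{R_1}$. Choose $F$ finitely generated over $k$ with $g\in G_F$. Let $T$ be a transcendence basis of $F/k$, and complete it to a transcendence basis $T\sqcup T'$ of $\CC/k$. The set $T$ is finite and $T'$ has cardinality $2^{\aleph_0}$.

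By permuting this basis, we find automorphisms $\sigma_i\in\Aut(\CC/k)$, indexed by a set $I$ of cardinality $2^{\aleph_0}$, such that the $\sigma_i(T)$ are pairwise disjoint subsets of $T'$. The fields $\sigma_i(F)$ are algebraically independent over $k$. Since $k$ is algebraically closed, they are linearly disjoint, so their tensor product embeds in $\CC$. Extend $\sigma_i$ to $L$ by the identity on $E$, and put $g_i=\sigma_ig\sigma_i^{-1}\in G_{\sigma_i(F)}$. For a function $\epsilon\colon I\to\{0,1\}$, the residue maps define a homomorphism
\[
\bigotimes_{i\in I}\sigma_i(R_{\epsilon(i)}\cap F)\longrightarrow k .
\]
By Lemma~\ref{lem:chevalley}, it is induced by some $R_\epsilon\in\VV_k$. The ring $R_\epsilon\cap\sigma_i(F)$ dominates the valuation ring $\sigma_i(R_{\epsilon(i)}\cap F)$ of $\sigma_i(F)$, so the two are equal. The last assertion of Proposition~\ref{prop:retraction} gives
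\[
\rho_{R_\epsilon}(g_i)=\rho_{\sigma_i(R_{\epsilon(i)})}(g_i)=\rho_{R_{\epsilon(i)}}(g).
\]
Hence $g_i\in N_{R_\epsilon}$ if and only if $\epsilon(i)=0$, and the groups $N_{R_\epsilon}$ are pairwise distinct.

Finally, let $k'\subset\CC$ be the algebraic closure of $k(T')$. It is isomorphic to $\CC$ over $k$, so $G_{k'}\simeq G$. The fields $F$ and $k'$ are linearly disjoint over $k$, so $F(X)\cap k'(X)=E$ and $G_F\cap G_{k'}=G_k$. In particular $g\notin G_{k'}$. Proposition~\ref{prop:retraction}, applied to $k'$, gives a retraction of $G$ onto its proper subgroup $G_{k'}$. Thus $G_{k'}\simeq G$ is a proper quotient of $G$.\qed

\subsection{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{sec:proofAB}
The variety $X$ is now arbitrary.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
If $X$ is not ruled, then (2), (3) and (4) follow from Theorem~\ref{thm:D}, since an ordered group is torsion-free. If $X$ is ruled, then $G$ contains $\PGL_2(\CC)$. This subgroup is simple, uncountable and has torsion, and every homomorphism to a countable group is trivial on it. So (2), (3) and (4) all fail.

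We turn to countable quotients, assuming $G\ne1$. If $X$ is not ruled, a non-trivial countable quotient exists by (2). If $X$ is ruled and $n\ge3$, it exists by Theorem~\ref{thm:BLZ}. If $X$ is a ruled surface over an irrational smooth projective curve $B$, then
\[
G=\PGL_2(\CC(B))\rtimes\Aut(B).
\]
When $\Aut(B)\neq1$, we apply (2) to the non-ruled variety $B$. When $\Aut(B)=1$, the parity of the order of the determinant at a point of $B$ is a surjection $G\to\ZZ/2$.

The remaining varieties are birational to $\PP^1$ or $\PP^2$. For $n\le2$, the group $\Bir(\PP^n)$ is normally generated by the uncountable simple group $\PGL_{n+1}(\CC)$; for $n=2$ see \cite[Lemma 4.4]{BY}. So it has no non-trivial countable quotient.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
An uncountable simple group has no non-trivial countable quotient. If $\Bir(X)$ is such a group, then $X$ is birational to $\PP^1$ or $\PP^2$ by Theorem~\ref{thm:B}. The group $\Bir(\PP^2)$ is not simple \cite{CL}, whereas $\Bir(\PP^1)$ is.
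\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dP2}]
Fix a general fiber of $X/B$. For a general point $p$ of this fiber, the blow-up of the fiber at $p$ is a del Pezzo surface of degree $1$. There is a section of $X/B$ through $p$ \cite[Theorems IV.6.8 and IV.6.10]{Kol}. By openness of ampleness, the blow-up of the generic fiber at the corresponding $\CC(B)$-point is also a del Pezzo surface of degree $1$. Its Bertini involution induces a birational involution of the generic fiber, whose only base point is this $\CC(B)$-point. Distinct points $p$ thus give distinct elements of $\Bir(X)$. So $\Bir(X)$ is uncountable and Theorem~\ref{thm:A} applies.
\end{proof}

\section{Simple subnormal subgroups}\label{sec:subnormal}

Until \S\ref{sec:proofC}, we take $X=B\times\PP^1$, with $B$ smooth and projective and $n\ge3$. We write $K=\CC(B)$ and $L=K(t)$.

\subsection{An action on a tree}
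Fix $d$ as in Proposition~\ref{prop:bound}. Call a link $\chi$ \emph{heavy} if it is vertical of type II with $\covgon(\chi)>d$, and \emph{light} otherwise. Every link is light or vertical, and possibly both. By Proposition~\ref{prop:bound}, the links of an elementary relation are all light or all vertical.

\begin{mydef}
A \emph{light class} is an equivalence class of models for the relation of being joined by a chain of light links. \emph{Vertical classes} are defined in the same way. Let $\TT$ be the bipartite graph whose vertex set is the disjoint union of the set of light classes and the set of vertical classes. Its edges are the classes of models under chains of links that are both light and vertical. Each edge joins the light class and the vertical class that contain it.
\end{mydef}

The group $G$ acts on $\TT$ and preserves the bipartition.

\begin{lem}
The graph $\TT$ is a tree.
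\end{lem}

\begin{proof}
For a vertex $z$ of $\TT$, let $\St(z)$ be the union of the closed half-edges at $z$. It is contractible. We define a continuous map $\mathcal S\to\TT$ as follows. A model goes to the midpoint of the edge containing it. A light (resp.\ vertical) link goes to the geodesic joining the images of its ends inside $\St(z)$, where $z$ is their light (resp.\ vertical) class. If the link is both light and vertical, both rules give the constant path. The boundary of each face is mapped into a single $\St(z)$, so the map extends over the faces.

As $\mathcal S$ is connected, so is $\TT$. Given a closed edge path in $\TT$, choose a model in each of its edges. Two consecutive models belong to a common vertex $z$. So they are joined by a chain of links whose image lies in $\St(z)$. These chains form a loop in $\mathcal S$ whose image is homotopic to the given path. By Theorem~\ref{thm:sarkisov}, the path is null-homotopic.
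\end{proof}

Let $z_0$ be the vertical class of the model $X/B$. A vertical link does not change the function field of the base, viewed inside $L$. So for $g\in G$, every model $Y/S$ in $gz_0$ satisfies $\CC(S)=g(K)$. In particular,
\begin{equation}\label{eq:stab}
\text{the stabilizer of $gz_0$ preserves the subfield $g(K)$.}
\end{equation}

\begin{lem}\label{lem:divisor}
Let $\Gamma\subset B$ be a prime divisor with $\covgon(\Gamma)>d$, and let $M=Y/S$ be a model in $z_0$. Then $\Gamma$ is a divisor on $S$, and a unique prime divisor $D_\Gamma(M)$ of $Y$ maps onto it. As a valuation of $L$, the divisor $D_\Gamma(M)$ depends only on the edge of $\TT$ containing $M$.
\end{lem}

\begin{proof}
The fibers of a resolution of a klt pair are rationally chain connected \cite{HM07}, so its exceptional divisors are uniruled. Since $\Gamma$ is not uniruled, it is a divisor on every base of a rank $r$ fibration with function field $K$.

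Some prime divisor $D\subset Y$ maps onto $\Gamma$. It is $\QQ$-Cartier and misses the general fiber of $Y/S$. As $\rho(Y/S)=1$, it is numerically trivial over $S$. The fiber over a general point of $\Gamma$ is a connected curve that meets $D$, so it is contained in $D$. This proves uniqueness.

Consider a vertical link between models $M_1=Y_1/S_1$ and $M_2=Y_2/S_2$ in $z_0$, given by a rank $2$ fibration with total space $T$. Suppose that $D_\Gamma(M_1)\ne D_\Gamma(M_2)$. Both are divisors on $T$ that map onto $\Gamma$. By uniqueness, $T\dashrightarrow Y_1$ contracts the second and $T\dashrightarrow Y_2$ contracts the first. So the link is of type II, with associated divisor $\Gamma$, and is heavy. Hence light vertical links preserve $D_\Gamma$.
\end{proof}

We say that $g\in G$ is \emph{$2$-tangent to the identity} at a point $x\in X$ if it preserves $\OO_{X,x}$ and acts trivially on $\OO_{X,x}/\mm_x^3$. These elements form a subgroup of $G$.

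\begin{lem}\label{lem:move}
Let $e,e'$ be two edges of $\TT$ at $z_0$, possibly equal, and let $x\in B\times\A^1$. There is an element $j\in G$, $2$-tangent to the identity at $x$, such that $jz_0=z_0$ and $je\ne e'$.
\end{lem}

\begin{proof}
Let $b\in B$ be the image of $x$, and choose models $M\in e$ and $M'\in e'$. Let $H$ be very ample on $B$. For $m$ large, take a general section $s_0$ of $\OO_B(mH)$. Its zero locus $\Gamma$ is smooth and irreducible, and avoids $b$.

If the canonical bundle of a smooth projective variety is $p$-very ample, then its covering gonality is at least $p+2$ \cite[Theorem 1.10]{BDELU}. By adjunction, $\covgon(\Gamma)>d$ for $m$ large. All but finitely many prime divisors of $X$ are divisors on both $M$ and $M'$. As $\Gamma$ is general, we get
\[
D_\Gamma(M)=D_\Gamma(M')=\Gamma\times\PP^1 .
\]

Choose a non-zero section $s$ of $\OO_B(mH)$ vanishing to order at least $3$ at $b$. The function $a=s/s_0$ lies in $\mm_b^3$ and has a pole along $\Gamma$. Let $j$ be the birational map $(y,t)\mapsto(y,t+a(y))$. It is $2$-tangent to the identity at $x$.

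Let $P\to B$ be the $\PP^1$-bundle obtained by completing the total space of $\OO_B(mH)$. The map $\chi\colon X\dashrightarrow P$, $(y,t)\mapsto t\,s_0(y)$, is the elementary transformation centered at $\Gamma\times\{\infty\}$. It is a vertical link, so $P/B$, marked by $\chi^{-1}$, is a model in $z_0$. The map $\chi j\chi^{-1}$ is the translation by $s$, which is an automorphism of $P/B$. Hence $j$ fixes this model, and $jz_0=z_0$.

Finally, $j$ acts trivially on $K$ and contracts $\Gamma\times\PP^1$. Therefore $D_\Gamma(jM)=jD_\Gamma(M)\ne D_\Gamma(M')$, and $je\ne e'$ by Lemma~\ref{lem:divisor}.
\end{proof}

\subsection{Cross-ratios of rulings}
Assume now that $G$ does not preserve $K$, and let $\KK=\{g(K)\mid g\in G\}$. For $K'\in\KK$, the $K'$-linear derivations of $L$ form an $L$-line $\ell(K')\subset\Der_\CC(L)$. This line determines $K'$, which is its field of constants. Let $V\subseteq\Der_\CC(L)$ be the $L$-span of all these lines. Its dimension $r$ is at least $2$. The group $G$ acts semilinearly on $V$ by $\delta\mapsto g\delta g^{-1}$.

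Let $\mathbf K=(K_1,\dots,K_{r+2})$ be a tuple of elements of $\KK$, and choose generators $\delta_i\in\ell(K_i)$. For $i,j\le4$, put
\[
[ij]=\delta_i\wedge\delta_j\wedge\delta_5\wedge\dots\wedge\delta_{r+2}\in\textstyle\bigwedge^rV .
\]
We call $\mathbf K$ \emph{admissible} if $[14]$ and $[23]$ are non-zero. As in classical web geometry, we then define its \emph{cross-ratio}
\[
c(\mathbf K)=\frac{[13]}{[14]}\cdot\frac{[24]}{[23]}\in L .
\]
It does not depend on the choice of the $\delta_i$, and $c(g\mathbf K)=g(c(\mathbf K))$ for all $g\in G$.

\begin{lem}\label{lem:cross}
There are $n$ admissible tuples whose cross-ratios are algebraically independent over $\CC$.
\end{lem}

\begin{proof}
We first find a cross-ratio that depends on $t$. Choose a basis $\delta_1,\delta_2,\delta_5,\dots,\delta_{r+2}$ of $V$ consisting of generators of lines $\ell(K_i)$, with $K_1=K$ and $\delta_1=\partial_t$. Take a point $x=(b,t_0)\in B\times\A^1$ at which these vector fields are regular and linearly independent. Since $\delta_2(x)$ is not tangent to the fiber over $b$, there is $a\in\mm_b\subset\OO_{B,b}$ with $\delta_2(a)(x)\ne0$.

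Let $\tau,\mu$ be the $K$-automorphisms of $L$ given by $\tau(t)=t+a$ and $\mu(t)=(1+a)t$. Both preserve $\OO_{X,x}$ and act trivially modulo $\mm_b\OO_{X,x}$. The derivations $\delta_3=\tau^{-1}\delta_2\tau$ and $\delta_4=\mu^{-1}\delta_2\mu$ generate the lines of $K_3=\tau^{-1}(K_2)$ and $K_4=\mu^{-1}(K_2)$. Evaluating them on $\OO_{B,b}$ and on $t$, we find
\[
\delta_3\equiv\delta_2+\delta_2(a)\,\partial_t,\qquad
\delta_4\equiv\delta_2+t\,\delta_2(a)\,\partial_t\pmod{\mm_b\OO_{X,x}} .
\]
So along the fiber over $b$, near $x$, we have
\[
[13]=[14]=[12],\qquad[23]=-\delta_2(a)\,[12],\qquad[24]=-t\,\delta_2(a)\,[12].
\]
The tuple $\mathbf K=(K_1,\dots,K_{r+2})$ is thus admissible. Its cross-ratio $c$ is regular at $x$ and restricts to $t$ on this fiber. In particular $\partial_tc\,(x)=1$.

Let $a_1,\dots,a_{n-1}\in\mm_b$ be local parameters on $B$. Let $\tau_i$ be the $K$-automorphism of $L$ with $\tau_i(t)=t+a_i$. The differential of $\tau_i(c)=c(\tau_i\mathbf K)$ at $x$ is $dc+da_i$. Hence $c,\tau_1(c),\dots,\tau_{n-1}(c)$ have linearly independent differentials at $x$, and are algebraically independent.
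\end{proof}

The vertices of $\TT$ given by these tuples need not lie on one segment. We now move them onto a segment, without changing the differentials of the cross-ratios at a general point.

\begin{prop}\label{prop:AH}
If $n\ge3$ and $G$ does not preserve $K$, then $G$ is acylindrically hyperbolic.
\end{prop}

\begin{proof}
Take $n$ tuples as in Lemma~\ref{lem:cross}, with cross-ratios $c_1,\dots,c_n$. Let $K_1,\dots,K_m$ be the distinct fields that occur in them; note that $m\ge2$. Write $K_i=g_i(K)$ and $z_i=g_iz_0$, and choose generators $\delta_i\in\ell(K_i)$. The vertices $z_i$ are distinct, because the fields $K_i$ are.

Choose $f_1,\dots,f_r\in L$ such that $\delta\mapsto(\delta f_1,\dots,\delta f_r)$ is an isomorphism $V\to L^r$. This identifies the brackets $[ij]$ with $r\times r$ determinants. Let $x\in X$ be a general point. We may assume that:
\begin{itemize}
\item the $f_l$ and the $\delta_i$ are regular at $x$;
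\item the determinants in the denominators of $c_1,\dots,c_n$ do not vanish at $x$;
\item the differentials $dc_1,\dots,dc_n$ are linearly independent at $x$;
\item each $g_i^{-1}$ is a local isomorphism at $x$, with $g_i^{-1}(x)\in B\times\A^1$.
\end{itemize}

For $1<i<m$, let $e_i^-$ and $e_i^+$ be the edges at $z_i$ pointing towards $z_{i-1}$ and $z_{i+1}$. Lemma~\ref{lem:move}, conjugated by $g_i$, gives $j_i\in G$ which is $2$-tangent to the identity at $x$, fixes $z_i$, and satisfies $j_ie_i^+\ne e_i^-$. Define
\[
h_1=h_2=1,\qquad h_{i+1}=h_ij_i\quad(1<i<m),\qquad u_i=h_iz_i .
\]
For $1<i<m$, the triple $(u_{i-1},u_i,u_{i+1})$ is the image of $(z_{i-1},z_i,j_iz_{i+1})$ under $h_i$. So the segments $[u_{i-1},u_i]$ and $[u_i,u_{i+1}]$ meet only at $u_i$. Since $\TT$ is a tree, all the $u_i$ lie on the segment $[u_1,u_m]$.

In each of the $n$ tuples, replace every field $K_i$ by $h_i(K_i)\in\KK$. As $h_i$ is $2$-tangent to the identity at $x$, we have
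\[
(h_i\delta_ih_i^{-1})(f_l)\equiv\delta_i(f_l)\pmod{\mm_x^2}.
\]
The new tuples are therefore admissible, and their cross-ratios $c_1',\dots,c_n'$ agree with $c_1,\dots,c_n$ modulo $\mm_x^2$. Their differentials at $x$ are linearly independent, so $L$ is a finite extension of $\CC(c_1',\dots,c_n')$. By \eqref{eq:stab}, an element of $G$ that fixes $[u_1,u_m]$ pointwise preserves every field $h_i(K_i)$. It then fixes $c_1',\dots,c_n'$. Hence the pointwise stabilizer of $[u_1,u_m]$ is finite.

Both $u_1$ and $u_m$ lie in the orbit of $z_0$. By Lemma~\ref{lem:move} with $e=e'$, there is $\alpha\in G$ fixing $u_1$ and moving the first edge of $[u_1,u_m]$. Likewise, there is $\beta\in G$ fixing $u_m$ and moving the last edge. The vertices $\alpha^{-1}u_m,\ u_1,\ u_m,\ \beta u_1$ then lie in this order on a geodesic, and $\beta\alpha$ sends the first two to the last two, in the same order. So $\beta\alpha$ is hyperbolic and its axis contains $[u_1,u_m]$. The group $G$ is uncountable, hence not virtually cyclic, and Theorem~\ref{thm:AH}(1) applies.
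\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}\label{sec:proofC}
The group $\PSL_2(\CC(B))$ is simple, so the condition is sufficient. Conversely, let $N$ be an uncountable simple subnormal subgroup of $G$. By Theorem~\ref{thm:B}, the variety $X$ is ruled. We may thus assume $X=B\times\PP^1$, with $B$ smooth and projective of any dimension. Put $K=\CC(B)$.

Suppose that $G$ does not preserve $K$. Then either $n\ge3$ or $X$ is a rational surface. In both cases $G$ is acylindrically hyperbolic, by Proposition~\ref{prop:AH} and Theorem~\ref{thm:AH}(4) respectively. Applying Theorem~\ref{thm:AH}(2) along a subnormal chain, we see that $N$ is acylindrically hyperbolic. This contradicts Theorem~\ref{thm:AH}(3).

So $G$ preserves $K$. Then $G=\PGL_2(K)\rtimes\Aut(K/\CC)$, and $P=\PSL_2(K)$ is a simple normal subgroup of $G$. Its centralizer in $G$ is trivial. Indeed, suppose that $A\sigma$ centralizes $P$, with $A\in\PGL_2(K)$ and $\sigma\in\Aut(K/\CC)$. Since $\sigma$ centralizes $\PSL_2(\CC)$, so does $A$, whence $A=1$. Then $\sigma$ commutes with all translations $t\mapsto t+a$ with $a\in K$, whence $\sigma=1$.

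Let $N=N_0\lhd\dots\lhd N_s=G$. We show by descending induction that $P\subseteq N_i$. If $P\subseteq N_{i+1}$, then $P\cap N_i$ is a normal subgroup of $P$ containing $[P,N_i]$. The latter group is non-trivial, since $N_i\ne1$ and $P$ has trivial centralizer. So $P\subseteq N_i$. Finally, $P$ is a non-trivial normal subgroup of the simple group $N$, and $N=P$.\qed

\end{document}
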